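\documentclass[11pt,a4paper]{article}
\usepackage[hmarginratio=1:1,bmargin=1.3in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[all]{xy}
\usepackage{enumerate}
\usepackage{hyperref}

\title{Quadratic forms, triality and Serre's Conjecture II\\ for groups of type $E_7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\Br}{\mathrm{Br}}
\newcommand{\cores}{\mathrm{Cores}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PGO}{\mathrm{PGO}}
\newcommand{\gm}{\mathbb{G}_{\mathrm m}}
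\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\car}{\mathrm{char}}
\newcommand{\cN}{\mathcal N}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be an arbitrary field of dimension at most $2$. This article establishes three results about semisimple simply connected $K$-groups.
\begin{itemize}
\item Serre's Conjecture II is true in type $E_7$: for every group $G$ of this type, $H^1(K,G)=1$.
\item If $\car(K)\neq 2$, the Tits algebra puts the groups of type $E_7$ in bijection with the Brauer classes of period dividing $2$ and index dividing $8$.
\item If $K$ is the function field of a curve over a complete discretely valued field with algebraically closed residue field, the conjecture is true over $K$ in all types and all characteristics.
\end{itemize}

\textbf{MSC Classes:} 11E72, 11E81, 12G05, 16K50, 20G10, 20G41.

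\textbf{Keywords:} Serre's Conjecture II, Galois cohomology, exceptional groups, Tits algebras, quadratic forms, triality.
\end{abstract}

\section{Introduction}

This article is about torsors under simply connected groups over fields of dimension $2$. Gille, Izquierdo and Lucchini Arteche \cite{GILA} have shown that these torsors are trivial when the field is complete for a discrete valuation. For groups of type $E_7$, their proof goes through the equality of period and index, which fails over general fields of dimension $2$. Our main purpose is to remove, for this type, every hypothesis on the field other than its dimension.

\paragraph{Serre's Conjecture II.} The statement in question goes back to 1962. The notions of dimension that we use are recalled in \S\ref{sec dim}.

\begin{conj}[Serre]\label{conj}
If $K$ has dimension $\leq 2$, then $H^1(K,G)=1$ for all semisimple simply connected $K$-groups $G$.
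\end{conj}

Shapiro's Lemma reduces the conjecture to absolutely almost simple groups. The classical types, $G_2$ and $F_4$ are known, by work of Merkurjev and Suslin, Bayer-Fluckiger and Parimala \cite{BP}, and Berhuy, Frings and Tignol \cite{BFT}. In the four other types, the results in the literature restrict either the group or the field. Chernousov, Garibaldi and Gille treated quasi-split groups not of type $E_8$ \cite{Che,Gar,Gi01}. More generally, Gille \cite{Gi01,Gi19} treated the groups of trialitarian type $D_4$, type $E_6$ and type $E_7$ whose Tits algebras have index at most $2$, $3$ and $4$ respectively. Recent work has reduced the conjecture to characteristic $0$ \cite{ILA}, shown that it is equivalent to its pseudo-reductive analogue \cite{Ngu}, and solved the companion Kneser--Tits problem \cite{Ces}.

In type $E_7$, the case left open is that of a Tits algebra of index $8$. We settle it.

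\begin{theorem}[Theorem \ref{thm E7}]\label{thm E7 intro}
Let $K$ be any field of dimension $\leq 2$. Then $H^1(K,G)=1$ for every simply connected $K$-group $G$ of type $E_7$.
\end{theorem}

Outside characteristic $2$, it is enough that the separable dimension be at most $2$. The only cases of the conjecture that the proof then uses are the classical groups and the split group of type $E_7$.

\paragraph{Classification of groups of type $E_7$.} We obtain Theorem \ref{thm E7 intro} from a complete list of these groups.

\begin{theorem}[Theorem \ref{thm classification}]\label{thm classification intro}
Let $K$ have separable dimension $\leq 2$ and characteristic $\neq 2$. The Tits algebra defines a bijection from the isomorphism classes of simply connected $K$-groups of type $E_7$ onto the classes in $\Br(K)[2]$ of index dividing $8$. The anisotropic groups are those of index $8$.
\end{theorem}

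The fields of dimension $2$ built by Merkurjev \cite{Mer} carry classes of period $2$ and index $8$, so the anisotropic case does occur.

Here is the idea of the proof. Every group $G$ of type $E_7$ over $K$ turns out to contain a subgroup of type $A_1+D_6$. By the classical case of the conjecture, $G$ is determined by its Tits algebra together with the quaternion algebra of the factor $A_1$. We must show that this quaternion algebra is irrelevant. Now a subgroup of type $3A_1+D_4$ lies in three subgroups of type $A_1+D_6$, and so it lets us trade one quaternion algebra for another. The main work is to construct enough groups of type $D_4$ with prescribed Tits algebras (Proposition \ref{prop key}), and to show that the resulting trades suffice (Proposition \ref{prop chain}).

\paragraph{Function fields over complete fields.} We do not prove Conjecture \ref{conj} over arbitrary fields in trialitarian type $D_4$ or in types $E_6$ and $E_8$. For these, we record an extension of the theorem of \cite{GILA} to a larger class of fields. It is a short consequence of that theorem and of field patching.

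\begin{theorem}[Theorem \ref{thm semiglobal}]\label{thm semiglobal intro}
Let $K_0$ be a complete discretely valued field and $K/K_0$ a finitely generated extension with $\dim(K_0)+\mathrm{trdeg}(K/K_0)\leq 2$. Then Conjecture \ref{conj} holds over $K$.
\end{theorem}

\subsection*{Outline of the article}
We gather the known results that we need in \S\ref{sec prel}. The two propositions on quaternion symbols mentioned above are proved in \S\ref{sec symbols}, which involves no algebraic groups. In \S\ref{sec subgroups} we convert the first of them into identities between torsors. Theorems \ref{thm E7 intro} and \ref{thm classification intro} follow in \S\ref{sec main}. Theorem \ref{thm semiglobal intro} is the subject of \S\ref{sec semiglobal}.

\section{Notations and Preliminaries}\label{sec prel}

For a field $K$ of characteristic $\neq 2$ we use the following conventions.
\begin{itemize}
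\item The group $\Br(K)[2]$ is written additively. A \emph{symbol} is the class $(a,b)$ of a quaternion algebra, possibly split. The classes split by $K(\sqrt a)$ are exactly the symbols $(a,b)$.
\item Quadratic forms are nondegenerate, $\pf a:=\qf{1,-a}$ and $\pf{a,b}:=\pf a\otimes\pf b$.
\item $\cN(a)$ is the group of nonzero values of $\pf a$. The conditions $b\in\cN(a)$, $a\in\cN(b)$ and $(a,b)=0$ are equivalent.
\end{itemize}

\subsection{Dimension and known cases of the conjecture}\label{sec dim}

We follow the definitions of Kato and Gille, as presented in \cite[\S2.1]{GILA}. A field $K$ has \emph{separable dimension} $\leq 2$ if $\mathrm{cd}_\ell(K)\leq 2$ for all primes $\ell\neq\car(K)$ and, when $\car(K)=p>0$, Kato's group $H^3_p(L)$ vanishes for all finite separable $L/K$. It has \emph{dimension} $\leq 2$ if moreover, in characteristic $p$, this vanishing holds for all finite $L/K$ and $[K:K^p]\leq p^2$. Both properties pass to separable algebraic extensions.

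\begin{theorem}\label{thm known}
Let $K$ have separable dimension $\leq 2$ and let $G$ be an absolutely almost simple simply connected $K$-group. Then $H^1(K,G)=1$ in each of the following cases.
\begin{enumerate}[(a)]
\item $G$ is of classical, non-trialitarian type \cite{BP,BFT}, or of type $G_2$ or $F_4$ \cite[Cor.~6.0.3]{Gi19}.
\item $G$ is split of type $E_7$ \cite{Che,Gar,Gi01}.
\item $G$ is of trialitarian type $D_4$, of type $E_6$ or of type $E_7$, with Tits algebras of index at most $2$, $3$ or $4$ respectively \cite[Thm.~8.1.5, 8.2.4, 8.3.2]{Gi19}.
\item $G$ is of type $E_8$ and $\mathrm{Gal}(K^\sep/K)$ is a pro-$\ell$-group \cite[Thm.~8.4.1]{Gi19}.
\end{enumerate}
\end{theorem}

\emph{From here to the end of \S\ref{sec subgroups}, the field $K$ is infinite, of characteristic $\neq 2$ and of separable dimension $\leq 2$.}

\subsection{Quadratic forms}

Our reference is \cite{EKM}. Since $\mathrm{cd}_2(K)\leq 2$, the theorems of Merkurjev and Suslin show that $I^3K=0$ and that the Clifford invariant
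\[e_2:I^2K\to\Br(K)[2],\qquad \pf{a,b}\mapsto(a,b),\]
is an isomorphism. For a finite separable extension $L/K$, the transfer $\Tr_*$ along the trace maps $I^2L$ to $I^2K$, and $e_2\circ\Tr_*=\cores\circ e_2$, cf.~\cite{Ara}. We shall use the following two facts repeatedly.
\begin{enumerate}[(Q1)]
\item A $4$-dimensional form in $I^2K$ represents all of $K^\times$, because it is isometric to each of its scalar multiples. Hence a form that contains it properly is isotropic.
\item If $\varphi$ and $\varphi'$ have positive dimension and $\varphi\perp-\varphi'$ is isotropic, then $\varphi$ and $\varphi'$ have a common nonzero value.
\end{enumerate}

The next lemma is due to Kahn \cite{Kahn}. We recall the argument.

\begin{lemma}\label{lem Kahn}
A class $A\in\Br(K)[2]$ of index $2^m$ is a sum of $m$ symbols.
\end{lemma}

\begin{proof}
Suppose that $A\neq0$ and write $A=e_2(q)$, with $q$ anisotropic of dimension $2n+2$. Then $A$ is a sum of $n$ symbols, so we need $n\leq m$. Let $K'$ be the fixed field of a pro-$2$-Sylow subgroup of $\mathrm{Gal}(K^\sep/K)$. By Springer's theorem $q_{K'}$ is anisotropic. A tower of $m$ quadratic extensions of $K'$ splits $A$, and hence makes $q$ hyperbolic. Over any field of this tower, (Q1) shows that an anisotropic form of dimension $\geq6$ has no subform $\pf a\otimes\qf{x,y}$. Its Witt index over a quadratic extension is therefore at most $1$. So at least $n$ steps are needed.
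\end{proof}

\begin{lemma}\label{lem slots}
Let $Q=(a,b)$ be a symbol and let $m\in K^\times$.
\begin{enumerate}[(i)]
\item One can write $Q=(c,x)$ with $c\in\cN(m)$ and $x\in K^\times$.
\item One can write $Q=(m\lambda,x)$ with $\lambda\in\cN(a)$ and $x\in K^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\pi:=\qf{a,b,-ab}$. A nonzero value $c$ of $\pi$ is the square of a pure quaternion, so $Q=(c,x)$ for some $x$. By (Q1), the forms
\[\pf m\perp-\pi\cong\pf{a,b}\perp\qf{-m}\quad\text{and}\quad m\pf a\perp-\pi\cong(\pf a\otimes\qf{m,-b})\perp\qf{-a}\]
are isotropic. Both assertions now follow from (Q2).
\end{proof}

\subsection{Corestrictions of symbols}

The following facts are classical and do not depend on the dimension of $K$. The first one is a special case of the Rosset--Tate formula.

\begin{lemma}\label{lem cores}
Let $F/K$ be a quadratic field extension with norm $N$, and let $a,y\in F^\times$.
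\begin{enumerate}[(i)]
\item There exist $\alpha,\beta\in K^\times$ such that, for all $\lambda,\mu\in K^\times$,
\[\cores(\lambda a,\mu y)=(\lambda\alpha,Ny)+(Na,\mu\beta).\]
\item If $c\in K^\times$ satisfies $(c,Na)=0$, then $(c,a)=(c,r)$ in $\Br(F)$ for some $r\in K^\times$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The projection formula reduces us to $\lambda=\mu=1$. It also settles the cases $a\in K$, $y\in K$ and $y/a\in K$, the last one because $(a,y)=(a,-y/a)$. Otherwise $\alpha a+\beta y=1$ with $\alpha,\beta\in K^\times$, and we apply $\cores$ to the relation $(\alpha a,\beta y)=0$.

(ii) Let $s:F\to K$ be a linear form with kernel $K$. The transfer $s_*\qf a$ is similar to $\pf{Na}$, so $s_*(a\pf c)$ is similar to the hyperbolic form $\pf{c,Na}$. Thus $a\pf c$ takes a value $r\in K$ on some nonzero vector. We may assume $r\neq0$, since an isotropic form is universal. Then $(c,ar)=0$.
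\end{proof}

\section{Sums of two symbols}\label{sec symbols}

\subsection{A decomposition adapted to a quartic extension}

The first result of this section splits a sum of two symbols in a way that is adapted to a third symbol. Conditions (2) and (3) below are the input for the construction of groups of type $D_4$ in Lemma \ref{lem D4}.

\begin{proposition}\label{prop key}
Let $Q$ and $R$ be symbols, let $f\in\cN(-1)$ be a non-square and let $x\in K^\times$. Put $F:=K(\sqrt f)$ and $B:=R+(f,x)$. There exist $u,c\in K^\times$ and $a,y\in F^\times$ such that
\begin{enumerate}[(1)]
\item $B+(f,u)$ is a symbol;
\item $B_F=(c,a)$;
\item $Q+(f,u)=\cores_{F/K}(a,y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem slots} (i) twice, to write
\[Q=(d,v)\ \text{ with } d\in\cN(f),\qquad R=(c,w)\ \text{ with } c\in\cN(d).\]
Choose $a_1\in F^\times$ of norm $d$. As $(c,d)=0$, Lemma \ref{lem cores} (ii) gives $r\in K^\times$ with $(c,a_1)=(c,r)$ over $F$. The element $a_0:=rwa_1$ then satisfies
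\[(c,a_0)=R_F=B_F\qquad\text{and}\qquad Na_0\in dK^{\times2}.\]
Both $-1$ and $-f$ are norms from $F$, so there is $y_0\in F^\times$ with $Ny_0=f$. Lemma \ref{lem cores} (i) provides $\alpha,\beta\in K^\times$ such that
\begin{equation}\label{eq cores}
\cores(\lambda a_0,\mu y_0)=(\lambda\alpha,f)+(d,\mu\beta)\qquad\text{for all }\lambda,\mu\in K^\times.
\end{equation}
Finally, Lemma \ref{lem slots} (ii), applied to $R=(c,w)$ and $m=x\alpha$, gives $\lambda\in\cN(c)$ and $z\in K^\times$ with $R=(x\alpha\lambda,z)$. Set
\[u:=\lambda\alpha,\qquad a:=\lambda a_0,\qquad y:=\beta v\,y_0.\]
Then $B+(f,u)=(xu,z)+(f,xu)=(xu,fz)$, which is (1). Condition (2) holds because $(c,\lambda)=0$. Condition (3) is \eqref{eq cores} with $\mu=\beta v$.
\end{proof}

\subsection{A chain lemma}

Proposition \ref{prop key} requires $f$ to be a sum of two squares, which leads to the following definition.

\begin{definition}
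Two classes $B,B'\in\Br(K)[2]$ are \emph{adjacent} if $B=R+(f,x)$ and $B'=R+(f,x')$ for some symbol $R$, some $f\in\cN(-1)$ and some $x,x'\in K^\times$.
\end{definition}

\begin{proposition}\label{prop chain}
Let $e\in\cN(-1)$ be a non-square and put $E:=K(\sqrt e)$. Let $B$ and $B'$ be sums of two symbols with $B_E=B'_E$. There is a sequence $B=B_0,B_1,\dots,B_n=B'$ in which consecutive classes are adjacent and $(B_j)_E=B_E$ for all $j$.
\end{proposition}

When $-1$ is a square, a single step will do. Otherwise we need the following variant of Witt's chain equivalence theorem.

\begin{lemma}\label{lem chain}
Suppose that $Z:=K(\sqrt{-1})$ is a quadratic extension of $K$. Let $\tau$ and $\tau'$ be ternary forms over $Z$ whose transfers are isometric to the same form $\psi$. There are ternary forms $\tau\cong\tau_0,\tau_1,\dots,\tau_n\cong\tau'$ over $Z$ such that $\Tr_*\tau_j\cong\psi$ for all $j$, and any two consecutive ones have a common binary subform.
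\end{lemma}

\begin{proof}
Let $V$ be the $6$-dimensional space of $\psi$. Extend $\psi$ and its bilinear form $b$ to $V_Z$, denote conjugation by a bar, and consider the hermitian form $h(x,y):=b(x,\bar y)$. Let $\Lambda$ be the $K$-variety of $3$-dimensional subspaces of $V_Z$ that are totally isotropic for $h$. It is a twisted form of the Grassmannian $\mathrm{Gr}(3,6)$, hence irreducible.

Call a subspace of $V_Z$ \emph{regular} if the restriction of $\psi$ to it is nondegenerate. If $W\in\Lambda(K)$ is regular, then $V_Z$ is the $b$-orthogonal direct sum of $W$ and $\overline W$, and $w\mapsto w+\bar w$ is an isometry $\Tr_*(\psi|_W)\cong\psi$. Conversely, an isometry $\Tr_*\tau\cong\psi$ yields such a decomposition with $\psi|_W\cong\tau$. So $\tau$ and $\tau'$ come from regular points $W,W'\in\Lambda(K)$. It suffices to join them by a chain of regular points of $\Lambda(K)$ in which consecutive members contain a common regular plane.

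The points of $\Lambda$ transversal to $\overline W$ are the graphs of the linear maps $S:W\to\overline W$ for which $(x,y)\mapsto\sqrt{-1}\,h(Sx,y)$ is hermitian. This identifies the $9$-dimensional affine $K$-space of hermitian forms on $W$ with an open subset of $\Lambda$. This space is spanned by the forms $\ell\bar\ell$, where $\ell$ runs over the linear forms on $W$. Since $K$ is infinite, those $\ell$ whose kernel is a regular plane are Zariski dense over $K$, and so they suffice. Fix a basis $\ell_1\bar\ell_1,\dots,\ell_9\bar\ell_9$ of this kind.

For $t=(t_1,\dots,t_9)$, let $S_j$ correspond to $t_1\ell_1\bar\ell_1+\dots+t_j\ell_j\bar\ell_j$ and let $W_j$ be its graph, so that $W_0=W$. The plane $\{x+S_jx:\ell_j(x)=0\}$ lies in both $W_{j-1}$ and $W_j$. Regularity of these nine planes and of the $W_j$ is an open condition on $t$, and it holds at $t=0$. The map $t\mapsto W_9$ is an open immersion. We have thus found a nonempty open subset $U\subseteq\Lambda$, contained in an affine space, all of whose $K$-points can be joined to $W$. Let $U'$ be the analogous subset for $W'$. Then $U\cap U'$ is a nonempty open subset of an affine space, so it has a $K$-point.
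\end{proof}

\begin{proof}[Proof of Proposition \ref{prop chain}]
Write $B+B'=(e,r)$ with $r\in K^\times$.

\emph{Case 1: $-1$ is a square in $K$.} Here $\cN(-1)=K^\times$. Let $q,q'\in I^2K$ be $6$-dimensional forms with Clifford invariants $B$ and $B'$. The form $q\perp-q'$ is Witt equivalent to $\pf{e,r}$, so its Witt index is at least $4$. Using (Q2) four times, and comparing determinants, we get
\[q\cong\varphi\perp x\pf f,\qquad q'\cong\varphi\perp x'\pf f,\qquad \dim\varphi=4.\]
Let $v$ be a nonzero value of $\varphi$. The form $\varphi\perp-v\pf f$ lies in $I^2K$ and is isotropic, so its Clifford invariant is a symbol $R$. We have $B=R+(f,-vx)$ and $B'=R+(f,-vx')$. Thus $B$ and $B'$ are adjacent.

\emph{Case 2: $Z:=K(\sqrt{-1})$ is a quadratic extension.} Let $N$ be its norm. By Lemma \ref{lem slots} (i), we can write $B=(v,Ny)+(Na,w)$ with $a,y\in Z^\times$ and $v,w\in K^\times$. Lemma \ref{lem cores} (i) then shows that $B=\cores(P)$ for a symbol $P$ over $Z$. In the same way $B'=\cores(P')$.

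For a ternary form $\tau$ over $Z$, put
\[B(\tau):=\cores\bigl(e_2(\tau\perp\qf{\det\tau})\bigr)=e_2\bigl(\Tr_*\tau\perp\Tr_*\qf{\det\tau}\bigr).\]
Note that $\Tr_*\qf z$ has determinant $-Nz$ for $z\in Z^\times$. Choose $d\in Z^\times$ with $Nd=e$. Then $\Pi:=\Tr_*\qf d$ is similar to $\pf e$. Let $n_P$ and $n_{P'}$ be the norm forms of $P$ and $P'$, and define ternary forms $\tau$ and $\tau'$ by
\[\tau\perp\qf d\cong d\,n_P,\qquad \tau'\perp\qf{rd}\cong rd\,n_{P'}.\]
Their determinants are $d$ and $rd$, so $B(\tau)=B$ and $B(\tau')=B'$. In the Witt ring of $K$,
\[\Tr_*\tau'-\Tr_*\tau=(\Tr_*\tau'+r\Pi)-(\Tr_*\tau+\Pi)+\pf r\otimes\Pi.\]
The right-hand side lies in $I^2K$ and has Clifford invariant $B'+B+(e,r)=0$. Hence $\Tr_*\tau\cong\Tr_*\tau'$. Take a chain $(\tau_j)$ as in Lemma \ref{lem chain} and put $B_j:=B(\tau_j)$.

The class $B_j+B$ is the Clifford invariant of $\Tr_*\qf{\det\tau_j}\perp-\Pi$. This is a $4$-dimensional form in $I^2K$ that becomes isotropic, hence hyperbolic, over $E$. So $(B_j)_E=B_E$.

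It remains to check adjacency. Write $\tau_{j-1}\cong\qf{z_1,z_2,z}$ and $\tau_j\cong\qf{z_1,z_2,z'}$. Their transfers have the same determinant, so $N(z'/z)$ is a square. By Hilbert's Theorem 90, $z'\in\mu zZ^{\times2}$ for some $\mu\in K^\times$. With $a:=-z_1z_2$ and $y:=-z_1z$, we have $B_{j-1}=\cores(a,y)$ and $B_j=\cores(a,\mu y)$. By Lemma \ref{lem cores} (i),
\[B_{j-1}=(\alpha,Ny)+(Na,\beta),\qquad B_j=(\alpha,Ny)+(Na,\mu\beta)\]
for some $\alpha,\beta\in K^\times$. Since $Na\in\cN(-1)$, these classes are adjacent.
\end{proof}

\section{Triality and subgroups of maximal rank}\label{sec subgroups}

We use freely the behaviour of the boundary map of a central extension under twisting, cf.~\cite[I, \S5.7]{Ser}.

\subsection{Groups of type $D_4$}

The three $8$-dimensional representations $W_1,W_2,W_3$ of the split group $\Spin_8$ identify its centre with $\{(z_1,z_2,z_3)\in\mu_2^3:z_1z_2z_3=1\}$. The boundary map therefore attaches to each class in $H^1(K,\PGO_8^+)$ a triple of elements of $\Br(K)[2]$ with sum zero. We call the triples obtained in this way \emph{trialitarian}. They consist of the classes of an algebra of degree $8$ with an orthogonal involution of trivial discriminant and of the two components of its Clifford algebra \cite[\S42]{KMRT}. The diagram automorphisms show that any permutation of a trialitarian triple is trialitarian.

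\begin{lemma}\label{lem D4}
Let $B\in\Br(K)[2]$ have index dividing $4$.
\begin{enumerate}[(i)]
\item The triple $(B,0,B)$ is trialitarian.
\item Let $F/K$ be a quadratic field extension and let $a,y\in F^\times$. Put $C:=\cores_{F/K}(a,y)$. If $F(\sqrt a)$ splits $B$, then $(B,C,B+C)$ is trialitarian.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D$ be a central simple algebra of degree $4$ and class $B$, with an orthogonal involution $\sigma$. Let $h$ be the hermitian form $\qf{1,-1}$ over $(D,\sigma)$. The adjoint involution on $M_2(D)$ is hyperbolic. So its discriminant is trivial and one component of its Clifford algebra is split \cite[(8.31)]{KMRT}. This gives a cocycle $\xi$ in $\PGO_8^+$ with boundary $(B,0,B)$, which twists $\Spin_8$ into $\Spin(h)$.

(ii) By (i) we may suppose that $M:=F(\sqrt a)$ has degree $4$ over $K$. Then $M$ embeds in $D$. By \cite[(4.14)]{KMRT}, we can choose the orthogonal involution $\sigma$ so that it induces the nontrivial automorphism of $M/F$. The torus $T:=R_{F/K}(R^1_{M/F}\gm)$ then embeds in $\SO(h)$ by $t\mapsto\mathrm{diag}(t,1)$.

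The preimage of $T$ in $\Spin(h)$ is commutative. Lifting and then squaring thus defines a homomorphism $\rho:T\to\Spin(h)$. Over $K^\sep$, the torus $T$ is the product of the rotation groups of two orthogonal planes, and the rotation $-1$ of a plane lifts to an element of square $-1$. Hence $\rho$ restricts to the norm on the $2$-torsion subgroup $R_{F/K}\mu_2$ of $T$, and we have a commutative diagram with exact rows
\[\xymatrix{
1\ar[r]&R_{F/K}\mu_2\ar[r]\ar[d]_{N}&T\ar[r]^{2}\ar[d]_{\rho}&T\ar[r]\ar[d]&1\\
1\ar[r]&\mu_2\ar[r]&\Spin(h)\ar[r]&\SO(h)\ar[r]&1.
}\]
The top row is the Weil restriction of the spin cover of $\SO(\pf a)$. Its boundary map sends the class of $y$ in $H^1(K,T)=F^\times/N_{M/F}(M^\times)$ to the difference of the Hasse invariants of $y\pf a$ and $\pf a$, that is, to $(a,y)\in\Br(F)[2]$. So the image of $y$ in $H^1(K,\SO(h))$ has boundary $C$.

The kernel of $\Spin(h)\to\SO(h)$ is the subgroup $\{(1,z,z)\}$ of the centre. Push our class to the adjoint group and undo the twist by $\xi$. The resulting element of $H^1(K,\PGO_8^+)$ has boundary $(B,0,B)+(0,C,C)$.
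\end{proof}

\subsection{Subgroups of type $A_1+D_6$}\label{sec A1D6}

Let $G_0$ be the split simply connected group of type $E_7$, with a split maximal torus, and let $V$ be its $56$-dimensional representation. The centre $\mu_2$ of $G_0$ consists of the elements acting on $V$ by scalars. The set $H^1(K,G_0^\ad)$ classifies the simply connected groups of type $E_7$, and the boundary map
\[\partial:H^1(K,G_0^\ad)\to\Br(K)[2]\]
gives the class of the Tits algebra. This algebra has degree $56$, so its index divides $8$.

For a root $\theta$, let $H_\theta\subset G_0^\ad$ be the stabilizer of $\theta^\vee(-1)\in G_0$ under conjugation. It is connected, since $G_0$ is simply connected. Its roots are $\pm\theta$ and the roots orthogonal to $\theta$, so it has type $A_1+D_6$. Torsors under this group were used by Petrov \cite{Pet} to construct Lie algebras of type $E_7$, and the invariants below appear in his work.

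As a representation of the simply connected cover $\SL_2\times\Spin_{12}$ of $H_\theta$,
\begin{equation}\label{eq branching}
V=(U\otimes V_{12})\oplus V_{32},
\end{equation}
where $U$, $V_{12}$ and $V_{32}$ are the standard, vector and half-spin representations. The scalars by which it acts on $V_{12}$ and $V_{32}$ identify the centre of $\Spin_{12}$ with $\mu_2^2$. The kernel of $\SL_2\times\Spin_{12}\to H_\theta$ consists of the central elements acting on $V$ by a scalar. So it is isomorphic to $\mu_2^2$ through its action on $U$ and $V_{12}$, and we get a boundary map
\[H^1(K,H_\theta)\to\Br(K)[2]\times\Br(K)[2],\qquad\eta\mapsto(Q,B).\]
Here $Q$ is the class of the quaternion algebra given by $H_\theta\to\PGL(U)$. The class $B$ is that of an algebra of degree $12$, so it is a sum of two symbols by Lemma \ref{lem Kahn}. By \eqref{eq branching}, the image of $\eta$ in $H^1(K,G_0^\ad)$ has Tits class $Q+B$.

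The map $\eta\mapsto(Q,B)$ is \emph{injective}. Indeed, the fibre through $\eta$ is a quotient of the set $H^1$ of the twist of $\SL_2\times\Spin_{12}$ by $\eta$, which is trivial by Theorem \ref{thm known} (a).

\begin{definition}
If $(Q,B)$ is the boundary of a class $\eta\in H^1(K,H_\theta)$, we denote by $\gamma(Q,B)$ the image of $\eta$ in $H^1(K,G_0^\ad)$.
\end{definition}

This does not depend on $\theta$, because the roots are conjugate under elements of $G_0(K)$ normalizing the torus.

\begin{lemma}\label{lem trade}
Let $Q_1,Q_2,Q_3$ be symbols such that $(Q_2+Q_3,\,Q_1+Q_3,\,Q_1+Q_2)$ is trialitarian. Then $\gamma(Q_1,Q_2+Q_3)$ and $\gamma(Q_3,Q_1+Q_2)$ are defined and equal.
\end{lemma}

\begin{proof}
We use the well-known triality model of $E_7$ (see for instance \cite{LM}). Fix a root $\theta_1$. The system $D_6$ orthogonal to it has a subsystem $D_2+D_4$, and we write $D_2=\{\pm\theta_2,\pm\theta_3\}$. Let $J\subset G_0^\ad$ be the corresponding subgroup of type $3A_1+D_4$. It is contained in $H_{\theta_i}$ for $i=1,2,3$. Restricting \eqref{eq branching} to its simply connected cover $\widetilde J=\SL_2^3\times\Spin_8$ gives
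\[V=(U_1\otimes U_2\otimes U_3)\oplus(U_1\otimes W_1)\oplus(U_2\otimes W_2)\oplus(U_3\otimes W_3),\]
where $U_i$ is the standard representation of the $i$-th factor. The kernel of $\widetilde J\to J$ is therefore
\[\nu=\{(\epsilon_1,\epsilon_2,\epsilon_3;\ \epsilon_2\epsilon_3,\epsilon_1\epsilon_3,\epsilon_1\epsilon_2):\epsilon_i\in\mu_2\}\cong\mu_2^3,\]
and it acts on $V$ by $\epsilon_1\epsilon_2\epsilon_3$.

By hypothesis, there is a class in $H^1(K,\PGL_2^3\times\PGO_8^+)$ whose boundary in $H^2(K,Z(\widetilde J))$ is the image of $(Q_1,Q_2,Q_3)\in H^2(K,\nu)$. Its boundary in $H^2(K,Z(\widetilde J)/\nu)$ vanishes, so it lifts to some $\zeta\in H^1(K,J)$. Projecting to $\PGL_2^3$ shows that $\zeta$ has boundary $(Q_1,Q_2,Q_3)$ in $H^2(K,\nu)$.

The image $\gamma$ of $\zeta$ in $H^1(K,G_0^\ad)$ thus has Tits class $A:=Q_1+Q_2+Q_3$. The image of $\zeta$ in $H^1(K,H_{\theta_i})$ has first invariant $Q_i$, and hence second invariant $A+Q_i$. So $\gamma=\gamma(Q_i,A+Q_i)$ for each $i$.
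\end{proof}

We now combine the last two lemmas with Proposition \ref{prop key}.

\begin{proposition}\label{prop move}
Let $Q$ be a symbol and let $B$ be a sum of two symbols.
\begin{enumerate}[(i)]
\item The class $\gamma(Q,B)$ is defined.
\item If $B'$ is adjacent to $B$ and $Q':=Q+B+B'$ is a symbol, then $\gamma(Q,B)=\gamma(Q',B')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $B=R+(f,x)$, with $R$ a symbol and $f\in\cN(-1)$ a non-square. Take $u$, $a$ and $y$ as in Proposition \ref{prop key}. Then $Q_3:=B+(f,u)$ is a symbol, and $C:=Q+(f,u)$ equals $\cores(a,y)$.

Let $b\in K^\times$ be such that $Q_1:=Q+(f,b)$ is a symbol, and put $Q_2:=(f,ub)$. We have
\[Q_1+Q_2=C,\qquad Q_2+Q_3=B+(f,b).\]
The class $B+(f,b)$ agrees with $B$ over $F=K(\sqrt f)$, so it is split by $F(\sqrt a)$. By Lemma \ref{lem D4} (ii), the symbols $Q_1,Q_2,Q_3$ satisfy the hypothesis of Lemma \ref{lem trade}. Hence both sides of
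\begin{equation}\label{eq move}
\gamma\bigl(Q+(f,b),\,B+(f,b)\bigr)=\gamma(Q_3,C)
\end{equation}
are defined, and they are equal. The right-hand side does not depend on $b$.

(i) If $B\neq0$, one of its two symbols is nonzero. Applying Lemma \ref{lem slots} (i) to that symbol with $m=-1$ puts $B$ in the above form, and we take $b=1$. If $B=0$, we apply Lemma \ref{lem trade} to $Q,0,0$, as Lemma \ref{lem D4} (i) allows.

(ii) Write $B=R+(f,x)$ and $B'=R+(f,x')$ with $f\in\cN(-1)$. If $f$ is a square, then $B=B'$ and $Q=Q'$. Otherwise, compare \eqref{eq move} for $b=1$ and $b=xx'$.
\end{proof}

The last ingredient produces subgroups of type $A_1+D_6$ in a given group. It consists in intersecting a parabolic subgroup with its Galois conjugate. This device goes back to Harder's work on the Hasse principle, and it is also used in \cite{Che,Gi01}.

\begin{lemma}\label{lem descent}
Let $\gamma\in H^1(K,G_0^\ad)$ and let $E/K$ be a quadratic extension. Suppose that $\gamma_E=\gamma(0,B_0)$ for some $B_0\in\Br(E)[2]$. Then $\gamma=\gamma(Q,B)$ for some pair $(Q,B)$ with $Q_E=0$.
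\end{lemma}

\begin{proof}
Let $G$ be the twist of $G_0$ by $\gamma$. By hypothesis $G_E$ has a subgroup of type $A_1+D_6$ whose first factor is split. So it has a cocharacter over $E$ that is geometrically conjugate to $\theta^\vee$. This cocharacter defines a parabolic $E$-subgroup. Let $Y$ be the $K$-variety of parabolic subgroups of $G$ of the same type.

As $Y(E)\neq\emptyset$, the variety $Y_E$ is rational, and the $K$-points of $R_{E/K}(Y_E)$ are dense. The Weyl group contains $-1$, so the pairs of opposite parabolic subgroups form a dense open subset of $Y\times Y$. We can therefore choose $P\in Y(E)$ opposite to its Galois conjugate $P'$.

The Levi subgroup $P\cap P'$ descends to $K$. Its connected centre $S$ is a $K$-torus of rank $1$, geometrically conjugate to $S_0:=\theta^\vee(\gm)$. It splits over $E$, because the determinant of its action on $\mathrm{Lie}(P)$ is a nontrivial character defined over $E$.

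It follows that $\gamma$ is represented by a cocycle that normalizes $S_0$ and twists it into $S$. Such a cocycle fixes $\theta^\vee(-1)$, so it takes values in $H_\theta$. Let $(Q,B)$ be its boundary. The twisted form $\SL_1(Q)$ of the factor $\SL_2$ contains $S$, whence $Q_E=0$.
\end{proof}

\section{Groups of type $E_7$ and their torsors}\label{sec main}

We begin with the classification, from which the vanishing theorem will follow.

\begin{theorem}\label{thm classification}
Let $K$ have separable dimension $\leq2$ and characteristic $\neq2$. The map $\partial:H^1(K,G_0^\ad)\to\Br(K)[2]$ is injective, and its image is the set of classes of index dividing $8$. A group of type $E_7$ is anisotropic if and only if its Tits algebra has index $8$.
\end{theorem}

\begin{proof}
Over a finite field everything follows from the theorems of Lang and Wedderburn, so we assume that $K$ is infinite.

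By Lemma \ref{lem Kahn}, a class of index dividing $8$ can be written $Q+B$, with $Q$ a symbol and $B$ a sum of two symbols. It is the image of $\gamma(Q,B)$, which exists by Proposition \ref{prop move} (i). This determines the image of $\partial$.

Let $\gamma$ and $\gamma'$ have the same image $A$, of index $2^m$ with $m\leq3$. We prove that $\gamma=\gamma'$ by induction on $m$, for all fields $K$ at once. If $m=0$, both classes come from $H^1(K,G_0)$, which is trivial by Theorem \ref{thm known} (b).

Let $m\geq1$, and write $A$ as a sum of $m$ symbols. By Lemma \ref{lem slots} (i), the first of them is split by $E:=K(\sqrt e)$ for some $e\in\cN(-1)$. Then $A_E$ is a sum of $m-1\leq2$ symbols. Its index is less than $2^m$, and in particular $E\neq K$. Proposition \ref{prop move} (i) and the induction hypothesis over $E$ give
\[\gamma_E=\gamma'_E=\gamma(0,A_E).\]
By Lemma \ref{lem descent}, we have $\gamma=\gamma(Q,B)$ and $\gamma'=\gamma(Q',B')$ with $Q_E=Q'_E=0$ and $Q+B=Q'+B'=A$.

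Thus $B_E=B'_E=A_E$. Take a sequence $B=B_0,\dots,B_n=B'$ as in Proposition \ref{prop chain}. Each class $Q_j:=A+B_j$ is split by $E$, so it is a symbol. Proposition \ref{prop move} (ii) now gives
\[\gamma=\gamma(Q_0,B_0)=\gamma(Q_1,B_1)=\dots=\gamma(Q_n,B_n)=\gamma'.\]

We turn to isotropy. If $A$ has index at most $4$, the corresponding group is given by $\gamma(0,A)$, so it contains $\SL_2$. Conversely, an isotropic group has a cocharacter defining a maximal parabolic subgroup. The index of $A$ divides the dimension of each weight space of this cocharacter on $V$. For the seven types of maximal parabolic subgroups, the top weight space has dimension $12$, $7$, $6$, $4$, $3$, $2$ or $1$. So the index is not $8$.
\end{proof}

\begin{theorem}\label{thm E7}
Let $K$ be a field of dimension $\leq2$, or a field of separable dimension $\leq2$ and characteristic $\neq2$. Then $H^1(K,G)=1$ for every simply connected $K$-group $G$ of type $E_7$.
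\end{theorem}

\begin{proof}[Proof when $\car(K)\neq2$]
By Lang's theorem we may assume that $K$ is infinite. After twisting, the injectivity of $\partial$ says that $H^1(K,G)\to H^1(K,G^\ad)$ has trivial image. So the map $H^1(K,\mu_2)\to H^1(K,G)$ induced by the inclusion of the centre is surjective.

By the previous proof, $G$ is the twist of $G_0$ by a cocycle $\eta$ with values in $H_\theta$. By \eqref{eq branching}, the centre of $G_0$ is the image of the central subgroup of $\Spin_{12}$ whose nontrivial element acts by $-1$ on both $V_{12}$ and $V_{32}$. Our surjective map therefore factors through $H^1(K,{}_\eta\Spin_{12})$, which is trivial by Theorem \ref{thm known} (a).
\end{proof}

\begin{proof}[Proof when $\car(K)=2$]
Here index $8$ does not occur. Indeed, $K^{1/2}$ splits $\Br(K)[2]$ and has degree at most $4$ over $K$. So Theorem \ref{thm known} (c) applies.
\end{proof}

As a consequence, the version of the conjecture for zero-cycles holds in every type except possibly $E_6$.

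\begin{corollary}
Let $K$ have dimension $\leq2$, and let $X$ be a torsor under a semisimple simply connected $K$-group $G$ with no factor of type $E_6$. Then $X$ has a zero-cycle of degree $1$. If moreover $G$ has no factor of trialitarian type $D_4$ or of type $E_8$, then $X(K)\neq\emptyset$.
\end{corollary}

\begin{proof}
The second assertion follows from Shapiro's Lemma and Theorems \ref{thm known} (a) and \ref{thm E7}. For the first, we need a point of $X$ over the fixed field of a pro-$\ell$-Sylow subgroup of $\mathrm{Gal}(K^\sep/K)$, for each prime $\ell$. Over such a field, factors of type $E_8$ are covered by Theorem \ref{thm known} (d). Trialitarian factors can remain only if $\ell=3$. Their Tits algebras are then split, and Theorem \ref{thm known} (c) covers them.
\end{proof}

\section{Function fields over complete discretely valued fields}\label{sec semiglobal}

This section is independent of the three preceding ones. Its starting point is the theorem of \cite{GILA}, namely Conjecture \ref{conj} for complete discretely valued fields of dimension $2$. The argument for $E_8$ is modelled on the use of patching over $p$-adic function fields in \cite{CTPS}, where the residue characteristics $2$, $3$ and $5$ are excluded in this type.

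\begin{theorem}\label{thm semiglobal}
Let $K_0$ be a complete discretely valued field and $K/K_0$ a finitely generated extension with $\dim(K_0)+\mathrm{trdeg}(K/K_0)\leq2$. Then $H^1(K,G)=1$ for every semisimple simply connected $K$-group $G$.
\end{theorem}

\begin{proof}
If $K/K_0$ is finite, this is the theorem of \cite{GILA}, or Steinberg's theorem when $\dim(K)=1$. Otherwise $K$ is the function field of a curve and $\dim(K_0)=1$, so the residue field of $K_0$ is algebraically closed \cite[\S2.1]{GILA}. These conditions pass to finite extensions of $K$, and we may take $G$ absolutely almost simple.

By Lang's theorems, $K_0$ is a $C_1$ field and the finite extensions of $K$ are $C_2$ fields. They have dimension $\leq 2$, and their Brauer classes of period $2$ or $3$ have index equal to their period \cite[Appendix]{Art}. Theorem \ref{thm known} (a) and (c) then cover every type except $E_8$. The split group of type $E_8$ is its own automorphism group, so it remains to treat this group $G$.

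Let $X$ be a $G$-torsor over $K$, and let $\mathcal C$ be a regular projective model of $K$ over the valuation ring of $K_0$. For $P\in\mathcal C$, let $K_P$ be the fraction field of the completed local ring at $P$. If $P$ has codimension $1$, its residue field is either finite over $K_0$ or the function field of a curve over an algebraically closed field. So $K_P$ has dimension $2$, and $X(K_P)\neq\emptyset$ by \cite{GILA}.

Hence $X$ extends to a torsor over an open subset of $\mathcal C$ containing all points of codimension $1$. By purity for reductive groups on regular surfaces \cite[Thm.~6.13]{CTS}, it extends to $\mathcal C$. The closed points of $\mathcal C$ have algebraically closed residue fields, so Hensel's Lemma gives $X(K_P)\neq\emptyset$ at these points too.

Harbater, Hartmann and Krashen have shown that a torsor under a connected $K$-rational linear group is trivial as soon as it has a $K_P$-point for every point $P$ of the closed fibre of $\mathcal C$; see \cite[Thm.~3.7]{HHK09} and \cite[\S5]{HHK15}. The split group $G$ is rational, so $X$ is trivial.
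\end{proof}

\end{document}
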